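\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pa}{\partial_\alpha}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\ls}{\lesssim}
\allowdisplaybreaks

\begin{document}
\title{Global 2d water waves with retreating point vortices and with continuous vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
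We study two dimensional gravity water waves of infinite depth whose vorticity moves away from the free surface. We prove global existence for small localized surface data in the presence of any number of point vortex pairs, of any strength and without symmetry, provided that their planar motion separates into descending pairs and that they start deep enough. If the surface data are not localized, and the data and the vortex forcing have size $\ep$, the lifespan is at least of order $\ep^{-4}$. We then show that every small localized surface datum belongs to a global solution whose vorticity is continuous, compactly supported and asymptotic to a travelling dipole. In this last result the initial vorticity is selected by the construction.
\end{abstract}
\maketitle

\section{Introduction}
We consider an ideal fluid of unit density which occupies a domain $\Omega(t)\subset\mathbb R^2=\mathbb C$ of infinite depth, below a free surface $\Sigma(t)$. Gravity is $-i$, and there is no surface tension. The velocity $v$, the pressure $\Pi$ and the vorticity $\omega$ satisfy
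\begin{equation}\label{euler}
\begin{cases}
v_t+v\cdot\nabla v=-\nabla\Pi-i,\quad \operatorname{div}v=0,\quad\operatorname{curl}v=\omega&\text{in }\Omega(t),\\
\Pi=0,\quad (1,v)\text{ is tangent to }(t,\Sigma(t))&\text{on }\Sigma(t).
\end{cases}
\end{equation}
The vorticity has compact support in $\Omega(t)$. It is either a bounded function or a sum $\sum\lambda_j\delta_{z_j(t)}$. In the second case \eqref{euler} holds away from the points $z_j$, and each $z_j$ moves with the velocity that remains after its own field $\lambda_ji/(2\pi\overline{(z-z_j)})$ is subtracted.

\subsection{Historical results}
\subsubsection{Irrotational case}
Wu proved local wellposedness for large Sobolev data \cite{Wu97} and almost global existence for small localized data \cite{Wu09}. Global existence is due to Ionescu and Pusateri \cite{IP} and to Alazard and Delort \cite{AD}; see also \cite{HIT,IT,AIT}. For data of size $\ep$ that are not localized, Zheng \cite{Zheng} obtained the lifespan $\ep^{-4}$; see also \cite{DIP,Wu20}.

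\subsubsection{Rotational case}
Long time results are known for constant vorticity \cite{IT2} and for small vorticity in three dimensions \cite{GP}. Su \cite{Su} proved local wellposedness with point vortices under the Taylor sign condition, and showed that this condition can fail near the surface. The main theorem of \cite{Su} gives the lifespan $\ep^{-2}$ for symmetric waves above one symmetric descending pair.

Recently L.~Su, Q.~Su and Wang \cite{SSW} removed the symmetry and proved global existence for localized data. They treat one pair of unit separation, small strength $\lambda$ and depth $H_0$, with $\lambda H_0^{-1/2}\ls\ep\ls\lambda H_0^{1/4}$. They point out that more general vorticity is an open problem. We know of no earlier global result for several pairs, or for dispersing waves above a vorticity that is a nonzero compactly supported function.

\subsection{Governing equation for the free boundary}
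Let $P$ be the projection onto negative frequencies, $\bar P=I-P$ and $\Lambda=|\pa|^{1/2}$. We call $f$ holomorphic if $f=Pf$. As in \cite{HIT}, let $Z=\al+W$ be the Riemann map from the lower half plane onto $\Omega(t)$. Put $R=\bar v\circ Z$ on the real line, let $\phi$ be a primitive of $\Re(RZ_\al)$, and let $Q=2P\phi$. Then $RZ_\al=Q_\al-iN$, where
\begin{equation}\label{flux}
N(\al,t)=\frac1\pi\Re\int\frac{d\omega(z,t)}{\al-Z^{-1}(z,t)}
\end{equation}
is the normal flux caused by the vorticity. The kinematic condition and Bernoulli's law become
\begin{equation}\label{ww}
D_tZ=\bar R,\qquad D_t\phi=\tfrac12|R|^2-\Im W,
\end{equation}
where
\[
Y=1/Z_\al,\qquad R=Y(Q_\al-iN),\qquad b=2\Re P(R\bar Y),\qquad D_t=\partial_t+b\pa .
\]
For any prescribed real function $N$, \eqref{ww} is a closed system for the holomorphic pair $(W,Q)$. The data for \eqref{euler} are $(W_0,Q_0)$ and $\omega_0$, and these can be chosen independently.

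\subsection{The main results}
Fix an integer $s\ge50$. Put $u^\pm=W\pm\Lambda Q$ and $S=t\partial_t+2\al\pa$. Let $\nu(t)$ be a continuous function with $\sum_{j\le2}\|\partial_t^jN\|_{H^{s+3}}\le\nu$. With $P_\lambda$, $\lambda\in2^{\mathbb Z}$, the Littlewood--Paley projections, define
\[
\cN=\|W\|_{H^{s+1}}+\|\Lambda Q\|_{2}+\|R\|_{H^{s+1/2}}+\nu,\qquad
X=\sum_{\pm,\lambda}(\lambda^{-1/10}+\lambda^{10})\|P_\lambda u^\pm\|_\infty .
\]
We use two assumptions on the surface data.
\begin{itemize}
\item[(H1)] \underline{Smallness.} $\|u^\pm(0)\|_{H^{s+2}}\le\ep$.
\item[(H2)] \underline{Localization.} $\|\al\pa u^\pm(0)\|_{H^5}\le\ep$.
\end{itemize}
The first result concerns the surface alone.

\begin{theorem}[Prescribed flux]\label{T1}
There are $\ep_0,\delta_0,C>0$ such that the following holds for $\ep\le\ep_0$. Assume (H1).
\begin{enumerate}
\item If $\sup\nu+\int\nu\,dt\le\ep$, then \eqref{ww} has a unique solution on $[0,\delta_0\ep^{-4}]$, and $\cN\le C\ep$ there.
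\item Assume also (H2), that $\nu+\|SN\|_2\le\ep\jt^{-5/4}$, and that $\al N_\al,\al N_{\al t}\in L^\infty_{loc}H^5$. Then the solution is global, and
\begin{equation}\label{decay}
X(t)\le C\ep\jt^{-1/2},\qquad\cN(t)\le C\ep\jt^{C\ep^2}.
\end{equation}
\end{enumerate}
If $N$ is given only on $[0,T]$, the conclusions hold up to time $T$.
\end{theorem}

\begin{definition}
A solution $z^0_1,\dots,z^0_{2n}$ of the point vortex system in the whole plane, defined for $t\ge0$, is \emph{retreating} if for each $l\le n$
\[
\lambda_{2l}=-\lambda_{2l-1}\ne0,\qquad z^0_{2l-1}-z^0_{2l}\to p_l\neq0,\qquad \dot z^0_{2l-1},\dot z^0_{2l}\to U_l\qquad(t\to\infty),
\]
where the $U_l$ are distinct and $\Im U_l<0$.
\end{definition}
Every single descending pair is retreating. Examples exist for all $n$ (see \S\ref{Spv}), and the vortices may interact in any way before they separate.

\begin{theorem}[Point vortices]\label{T2}
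Fix a retreating motion. There are $\ep_0,\delta_0>0$ such that the following holds for \eqref{euler}. Assume (H1), $\ep+d_0^{-1/4}\le\ep_0$ and $|z_j(0)-z_j^0(0)+id_0|\le\ep_0$.
\begin{enumerate}
\item The lifespan is at least $\delta_0(\ep+d_0^{-1/2})^{-4}$.
\item If (H2) holds, the solution is global. It satisfies \eqref{decay} with $\ep$ replaced by $\ep+d_0^{-1/4}$, and $-\Im z_j(t)\approx d_0+t$.
\end{enumerate}
For $n=1$ one may instead take strengths $\ell\lambda_j$ and positions $z_j(0)=\ell z^0_j(0)-i$, with $\ep+\ell^2\le\ep_0$. Then the lifespan is at least $\delta_0(\ep+\ell^2)^{-4}$, and the solution is global under (H2).
\end{theorem}

\begin{theorem}[Continuous vorticity]\label{T3}
The planar Euler equation has a nonzero, Lipschitz, compactly supported travelling wave $\omega_*(z-Ut)$, with $U$ in any prescribed downward direction, for which the following holds. Let $\ep_*=\ep+d_0^{-1/4}$ be sufficiently small. For \emph{every} $(W_0,Q_0)$ satisfying (H1) and (H2) there is a continuous, compactly supported $\omega_0$ such that \eqref{euler} has a global solution with data $(W_0,Q_0,\omega_0)$. It satisfies \eqref{decay} with $\ep$ replaced by $\ep_*$. The support of $\omega(t)$ stays within bounded distance of $-id_0+Ut$, and
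\begin{equation}\label{conv}
\|\omega(\cdot,t)-\omega_*(\cdot+id_0-Ut)\|_\infty\le C\ep_*^{1/2}\jt^{-1/21}.
\end{equation}
\end{theorem}

\begin{remark}
For a pair at unit depth with speed of order one, $\ell^2\ls\ep$ is the smallness condition of \cite{Su}. In that regime Theorem \ref{T2} removes the symmetry and raises the lifespan from $\ep^{-2}$ to $\ep^{-4}$, which is the bound of \cite{Zheng} for irrotational waves. Our theorems do not contain those of \cite{Su,SSW}. Both papers allow slow pairs, fewer derivatives and infinite energy, and the Sobolev bounds of \cite{SSW} are uniform in time.
\end{remark}

\begin{remark}
The strongest natural statement would be global existence for an open set of smooth vorticities. We do not prove this. In Theorem \ref{T3} the surface data are arbitrary, but $\omega_0$ depends on them, and we only show that $\omega_0$ is continuous.
\end{remark}

\subsection{Strategy of proof}
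\subsubsection{The surface}
We prove cubic energy estimates for \eqref{ww} with a general flux. For the high derivatives we use the fact, which we take from Wu \cite{Wu20}, that the operators $PD_t$ and $P|Y|^2\pa$ commute up to cubic terms. The normal form and the cubic correction to the linearized energy are those of Hunter, Ifrim and Tataru \cite{HIT}. Part (1) of Theorem \ref{T1} then follows from a Strichartz estimate, as in \cite{Zheng}. For part (2) we bound the modulus of the profile, as in \cite{IP,AD,IT}. We do this through its mass in short frequency intervals, so the phase correction is not needed.

\subsubsection{The vorticity}
The vorticity solves the planar Euler equation in a small external potential flow. We couple it to the surface by Schauder's theorem. This allows us to solve for the surface forward in time and for the vorticity \emph{backward} in time, starting from an exact dipole. An energy--Casimir functional then makes the error in the velocity integrable in time, and no filament can leave the dipole.

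Vortex pairs in the whole plane were constructed from $t=\infty$ by D\'avila, del Pino, Musso and Parmeshwar \cite{DDMP}. The energy--Casimir method goes back to Arnold, and variational constructions of dipoles are well known; see \cite{AC,CLZ}.

\subsection{Outline of the paper}
In \S\ref{Spre} we collect identities and coefficient bounds. Section \ref{Sen} contains the local theory and the energy estimates, and \S\ref{Slong} proves Theorem \ref{T1}. The coupling is carried out in \S\ref{Scoup}. Theorems \ref{T2} and \ref{T3} are proved in \S\ref{Spv} and \S\ref{Scont}.

\subsection{Notation and convention}
We write $|f|_j=\|f\|_{W^{j,\infty}}$ and $[f]_\sigma=\|f\|_2+\|Pf\|_{H^\sigma}$. The Hilbert transform is defined by $2P=I-i\mathbb H$, so that $|\pa|=\mathbb H\pa$. Put
\begin{gather*}
c=|Y|^2,\quad g=R\bar Y,\quad\rho=PR,\quad R_-=\bar PR,\quad\beta=Pg=Pb,\quad\gamma=P(c-1),\\
\cT=PD_t,\qquad X_1=X+\nu,\qquad X_2=X^2+\nu.
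\end{gather*}
By Bernstein's inequality, $X_1\ls\cN$. All a priori estimates are made under the assumption
\begin{equation}\label{A}
X_1\ll1,\qquad X_1\cN\le1 .
\end{equation}

\section{Preliminaries and basic analysis}\label{Spre}
\subsection{Product estimates}
\begin{lemma}\label{prod}
Let $h,h_1,h_2$ be holomorphic, $\sigma\ge0$ and $j,l\in\mathbb N_0$. Then
\begin{align}
&|\pa Pf|_j\ls|f|_{j+2},\qquad|Pf|_j\ls|f|_{j+1}+\|f\|_4,\label{p1}\\
&\|P(f\pa^j\bar h)\|_{H^\sigma}\ls\|Pf\|_{H^{\sigma+j}}|h|_1,\label{p2}\\
&\|P(f\bar h)\|_{H^l}\ls|f|_{l+j+1}\|h\|_{H^{-j}},\qquad\Big|\int\bar fh_1h_2\Big|\ls|f|_5\|h_1\|_{H^{-2}}\|h_2\|_{H^{-2}},\label{p3}\\
&[f_1f_2]_\sigma\ls[f_1]_\sigma|f_2|_1+[f_2]_\sigma|f_1|_1,\label{p4}\\
&\|\pa^{j_1}f_1\cdots\pa^{j_n}f_n\|_{H^\sigma}\ls\sum_k\|f_k\|_{H^{\sigma+j_1+\dots+j_n}}\prod_{m\ne k}|f_m|_1.\label{p5}
\end{align}
\end{lemma}
\begin{proof}
Decompose dyadically. Bernstein's inequality gives \eqref{p1}, and \eqref{p5} is the usual Moser estimate. In \eqref{p2} and \eqref{p3} the signs of the frequencies force $f$ to carry the largest one, so all derivatives may be put on $f$. In \eqref{p4} a negative output frequency requires a negative input frequency of at least half its size. In each case the spare derivative in the $L^\infty$ norms sums the diagonal interactions.
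\end{proof}

\subsection{Basic identities}
Let $\mu=\bar YR_\al-\beta_\al$ and $M=2\Re\mu$.
\begin{lemma}\label{ident}
Solutions of \eqref{ww} satisfy $YW_t=\bar g-b=P(\bar g-g)$ and
\begin{gather}
D_tY=cR_\al-MY,\qquad D_tc=c(b_\al-M),\qquad D_tR=i-iAY,\label{dt}\\
\cT W+P(cQ_\al)=\overline{R_-}+iP(cN),\qquad\cT Q-iW=iP(Ng).\label{WQ}
\end{gather}
Here $A=1+a$ is real, and
\begin{equation}\label{a}
a=i\bar RR_\al-i\pa P|R|^2+N_t-2\Re\pa\bar P(NYW_t).
\end{equation}
\end{lemma}
\begin{proof}
The formula for $W_t$ and the first identity in \eqref{WQ} restate $D_tZ=\bar R$. Differentiating that equation gives $D_tY=Y(b_\al-Y\bar R_\al)$, and hence the first two identities in \eqref{dt}. For the second identity in \eqref{WQ}, apply $2P$ to Bernoulli's law and use $P(b\bar Q_\al)=P(g\bar Q_\al)$.

Let $V=RZ_\al$. Then $V_t+(bV)_\al=Z_\al D_tR+R\bar R_\al$ and $\Re V=\phi_\al$. Bernoulli's law therefore gives $\Re(Z_\al D_tR)=-\Im Z_\al$. This is the last identity in \eqref{dt}, with $A$ real. Now apply $\bar P$ to
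\[
V_t+(bV)_\al=iW_\al-ia+R\bar R_\al .
\]
Since $\bar PV=-i\bar PN$ and $bV=|R|^2-YW_tV$, we find
\[
\bar Pa=i\bar P(\bar RR_\al)+\bar PN_t-\pa\bar P(NYW_t).
\]
Adding the complex conjugate gives \eqref{a}.
\end{proof}

\subsection{Estimates for the coefficients}
\begin{lemma}\label{coef}
Under \eqref{A} we have $|W_{tt}|_0\ls1$, $\|R_-\|_{H^{s+3}}\ls\nu$, $\|Y-1\|_{H^s}+\|c-1\|_{H^s}\ls\cN$, and
\begin{gather}
|Y-1|_9+|R|_9+|\beta|_8+|\gamma|_8+|W_t|_8+|Y_t|_7+|R_t|_7\ls X_1,\label{c1}\\
|\mu|_7+|a|_7+|\pa\bar Pg|_7+|(\beta-\rho)_\al|_7+|(\gamma-Y)_\al|_7+|D_ta|_0\ls X_2,\label{c2}\\
\|\beta-\rho\|_{H^{s+1/2}}+\|\gamma-(Y-1)\|_{H^s}\ls X_1\cN,\label{c3}\\
\|a\|_{H^{s+1/2}}+\|M\|_{H^s}+[\mu]_{s+1/2}\ls X_1\cN+\nu.\label{c4}
\end{gather}
Moreover, up to errors $O(\nu+\nu\cN)$ in $H^{s+1/2}$ and $H^s$ respectively,
\begin{equation}\label{c5}
Pa=-iP(R\bar\rho_\al),\qquad PM=P((Y-1)\bar\rho_\al)-P(\rho\bar Y_\al).
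\end{equation}
\end{lemma}
\begin{proof}
The norm $X$ controls $|W|_{10}+|Q_\al|_9$. We have
\begin{gather*}
R_-=-i\bar P(YN),\qquad\beta-\rho=P(R(\bar Y-1)),\qquad\gamma-(Y-1)=P|Y-1|^2,\\
\mu=(\bar Y-1)R_\al-(\beta-\rho)_\al+\pa R_-,\qquad P\mu=-P(R\bar Y_\al),\qquad\bar P\mu=\bar P(\bar YR_\al).
\end{gather*}
Also $\|R\|_4+\|Y-1\|_4\ls(X_1\cN)^{1/2}\le1$. All bounds except those for $W_{tt}$ and $D_ta$ follow from these formulas, Lemma \ref{ident}, \eqref{p1} and \eqref{p2}.

By \eqref{dt}, $|g_t|_2\ls X_1$ and $\|g_t\|_2\ls\cN$. Hence \eqref{p1} gives $|\partial_t(YW_t)|_1\ls1$, which bounds $W_{tt}$. Finally we differentiate \eqref{a} in $t$. The first two terms contribute $O(X_1^2)$ by \eqref{p1}, and the other two contribute $O(\nu)$ by \eqref{p2}.
\end{proof}

\section{Local wellposedness and energy estimates}\label{Sen}
\subsection{The model system}
Let $r,w$ be holomorphic and
\begin{equation}\label{model}
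\cT r+iP(Aw)=G,\qquad\cT w-P(cr_\al)=K,\qquad E(r,w)=\|\Lambda r\|_2^2+\int\frac Ac|w|^2 .
\end{equation}
\begin{lemma}\label{basic}
We have $|\frac d{dt}E|\ls X_2E+(\|\Lambda G\|_2+\|K\|_2)E^{1/2}$.
\end{lemma}
\begin{proof}
Since $\|\Lambda r\|_2^2=\int ir_\al\bar r$ and $b$ is real, \eqref{dt} gives
\[
\frac{dE}{dt}=2\Re\int ir_\al\overline{\cT r}+2\Re\int\frac Ac\bar wD_tw+\int\frac{D_ta+AM}c|w|^2 .
\]
Insert \eqref{model} and $D_tw=cr_\al+K+\bar P(bw_\al-cr_\al)$. The terms $\mp2\Re\int Ar_\al\bar w$ cancel. Apart from the sources and the last integral, there remains
\[
2\Re\int\overline{\bar P((A/c-1)w)}\;\bar P\big(bw_\al-(c-1)r_\al\big).
\]
By \eqref{p3} this is $O(X_1^2E)$.
\end{proof}

\subsection{Quasilinearization}\label{local}
For given $N$, the pair $(Y,\rho)$ determines $R=\rho-i\bar P(YN)$, and hence $(W_\al,Q_\al)$. In these variables \eqref{dt} gives
\[
\cT\rho+iP(A(Y-1))=-iPa-P(b\pa R_-),\qquad\cT Y-P(c\rho_\al)=P(c\pa R_--MY).
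\]
Let $3\le\sigma\le s$. By the formulas in \S\ref{Spre}, the right-hand sides and the coefficients are locally Lipschitz functions of
\[
(\rho,Y-1,N,N_t)\in H^{\sigma+1/2}\times H^\sigma\times H^{\sigma+2}\times H^{\sigma+2}.
\]
The first right-hand side, $a$ and $b$ take values in $H^{\sigma+1/2}$. The second right-hand side and $c-1$ take values in $H^\sigma$. The left-hand side is \eqref{model}, which $E$ symmetrizes.

Thus the system is quasilinear and symmetrizable, and the standard Friedrichs method applies (\cite[Ch.~16]{Tay}; for $N=0$ see \cite{HIT}). It gives a unique local solution, which continues while $\cN$ is bounded and $X_1$ is small. It also gives Lipschitz dependence in $H^{7/2}\times H^3$ on the data in that space and on $(N,N_t)\in L^1_tH^5$. We recover $W$ and $Q$ by integrating \eqref{WQ} in time. The top order identities below are justified by smoothing the data and $N$.

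The system is invariant under $(W,Q,N)\mapsto(k^{-2}W,k^{-3}Q,k^{-1}N)(k^2\al,kt)$. Under the hypotheses of Theorem \ref{T1}(2), the Lipschitz bound therefore controls the difference quotients in $k$. It follows that $SW\in H^4$ and $\Lambda SQ\in H^3$, locally uniformly in time.

\subsection{Cubic structure}
\begin{lemma}\label{cubic}
The pair $(\beta,\gamma)$ solves \eqref{model} with sources $G_0,K_0$ satisfying
\[
\|G_0\|_{H^{s+1/2}}+\|K_0\|_{H^s}\ls X_2\cN+\nu,\qquad|\pa G_0|_1+|\pa K_0|_1\ls X_2 .
\]
\end{lemma}
\begin{proof}
By \eqref{dt}, $D_tg=i\bar Y-iAc+g(\bar\beta_\al-\mu)$. For any $f$ we have $\cT Pf=PD_tf-P(b\pa\bar Pf)$. Hence
\[
G_0=P\big(-ia(1+\bar\gamma)+g(\bar\beta_\al-\mu)-b\pa\bar Pg\big),\qquad
K_0=P\big((c-1)\bar\beta_\al-cM-b\bar\gamma_\al\big).
\]
The pointwise bounds follow from \eqref{p1}, \eqref{c1} and \eqref{c2}. By \eqref{c5} the quadratic terms cancel. Up to $O(\nu+\nu\cN)$,
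\begin{align*}
G_0&=P\big(R(\bar Y\bar\beta_\al-\bar\rho_\al)\big)-iP(a\bar\gamma)-P(\beta\pa\bar Pg)-P(g\mu),\\
K_0&=P\big(\gamma\bar\beta_\al-(Y-1)\bar\rho_\al\big)-P(\beta\bar\gamma_\al-\rho\bar Y_\al)-P((c-1)M).
\end{align*}
We use \eqref{p4} for the last term in each line and \eqref{p2} for the others, together with \eqref{c1}--\eqref{c4}.
\end{proof}

\subsection{Higher order derivatives}
\begin{proposition}\label{high}
Assume (H1), \eqref{A} and $\sup\nu+\int\nu\ls\ep$. Then $\cN(t)\ls\ep\exp\big(C\int_0^tX^2\big)$.
\end{proposition}
\begin{proof}
\emph{Step 1: commutators.} Let $\mathcal L=(c\pa)^s$, $r=P\mathcal L\beta$ and $w=P\mathcal L\gamma$. Then $(r,w)$ solves \eqref{model} with
\[
G=P\mathcal LG_0+[\cT,P\mathcal L]\beta+i[Pa,P\mathcal L]\gamma,\qquad
K=P\mathcal LK_0+[\cT,P\mathcal L]\gamma-[Pc\pa,P\mathcal L]\beta .
\]
We claim that $\|G\|_{H^{1/2}}+\|K\|_2\ls X_2\cN+\nu$. For the terms with $G_0$ and $K_0$, apply \eqref{p5} with $\pa G_0$ or $\pa K_0$ as one factor. For $\mathcal O\in\{D_t,c\pa,a\}$ and $\Theta\in\{\beta,\gamma\}$,
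\begin{equation}\label{comm}
[P\mathcal O,P\mathcal L]\Theta=P[\mathcal O,\mathcal L]\Theta-P\mathcal O\bar P\mathcal L\Theta+P\mathcal L\bar P\mathcal O\Theta .
\end{equation}

Consider the first term. It vanishes for $\mathcal O=c\pa$. Since $[D_t,c\pa]=-Mc\pa$, the expression $[D_t,\mathcal L]\Theta$ consists of products of $M$, $\Theta_\al$ and copies of $c$, carrying $s-1$ derivatives in total. The expression $[a,\mathcal L]\gamma$ has the same form with the factors $a_\al$ and $\gamma$. Both obey the claim by \eqref{p5}, \eqref{c2} and \eqref{c4}.

In the last two terms of \eqref{comm} we may replace $\mathcal O$ by $b\pa$, $(c-1)\pa$ or $a$. Write $\mathcal L=\pa^s+\sum_{j=1}^se_j\pa^j$. Then $\|e_j\|_{H^{j-1/2}}\ls\cN$ by \eqref{p5}. For holomorphic $h$, \eqref{p2} gives
\[
\|\bar P\mathcal Lh\|_{H^{1/2}}+\|P\mathcal L\bar h\|_{H^{1/2}}\ls\cN|h_\al|_1 .
\]
Hence both terms are $O(X_1^2\cN)$ in $H^{1/2}$, by \eqref{p3} for the first and \eqref{p1} for the second. This proves the claim.

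\emph{Step 2: low frequencies.} Let $\mathcal H=\frac12\int\phi|\pa|\phi+(\Im W)^2\Re Z_\al\approx\|W\|_2^2+\|\Lambda Q\|_2^2$. Put $n_0=|\pa|\phi$ and $n=n_0+N$. Then
\[
\Im(Z_t\bar Z_\al)=n,\qquad b=c\phi_\al-\mathbb H(cn),\qquad|R|^2=c(\phi_\al^2+n^2).
\]
Using $2\mathbb H(\phi_\al n_0)=n_0^2-\phi_\al^2$, we obtain
\[
\frac{d\mathcal H}{dt}=\int N\Im W+\frac12\int cN(\phi_\al^2+nn_0)=O(\nu\cN).
\]

\emph{Step 3.} By \eqref{p5} and \eqref{c3}, $\|r-\pa^s\rho\|_{H^{1/2}}+\|w-\pa^sY\|_2\ls X_1\cN$. Interpolation then gives $\cN\approx(E(r,w)+\mathcal H)^{1/2}+\nu$. Lemma \ref{basic} and Gronwall's inequality finish the proof.
\end{proof}

\subsection{The scaling vector field}
\begin{proposition}\label{scal}
Under \eqref{A} and the hypotheses of Theorem \ref{T1}(2),
\[
\|SW\|_2+\|\Lambda SQ\|_{H^{-1}}+\|\pa SQ\|_{H^{-1}}\ls\ep\exp\Big(C\int_0^tX^2\Big).
\]
\end{proposition}
\begin{proof}
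The functions $\delta W=(S-2)W$, $\delta\phi=(S-3)\phi$ and $\delta N=(S-1)N$ solve the linearization of \eqref{ww}. We use the good unknowns
\[
\sigma=\Im(\delta W\bar Z_\al),\qquad q=\delta\phi-\Re(R\,\delta W).
\]
Since $Y\delta W=2iP(c\sigma)$, we have $\|\delta W\|_2\approx\|\sigma\|_2$.

Linearizing $\Im(Z_t\bar Z_\al)=|\pa|\phi+N$ gives $\sigma_t=|\pa|\delta\phi+\delta N+\pa\Im(\delta W\bar Z_t)$, and $\bar Z_t=R-b\bar Z_\al$. In $D_tq$ the terms containing $\delta b$ and $\delta R$ cancel, and we use \eqref{dt} for $D_tR$. The result is
\[
\sigma_t+(b\sigma)_\al=|\pa|q+f,\qquad D_tq+Ac\,\sigma=0,\qquad f=\delta N+2|\pa|\Im\bar P(NY\delta W).
\]
By \eqref{p3}, $\|f\|_2\ls\|\delta N\|_2+\nu\|\sigma\|_2$.

Let $r=Pq$, $w=P\sigma$ and $E_0=\int q|\pa|q+Ac\,\sigma^2$. We have $-2\int bq_\al|\pa|q=4\Im\int\bar gr_\al^2$, and so
\[
\frac{dE_0}{dt}=4\Im\int\bar gr_\al^2+\int c(D_ta-AM)\sigma^2+2\int Ac\,\sigma f .
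\]
As in \cite{HIT}, put $J=\int\bar Rwr_\al-\frac12(\bar Y-1)w^2$. Then $|J|\ls X_1E_0$ by \eqref{p3}. If we substitute the linear equations
\[
R_t=-i(Y-1),\qquad Y_t=R_\al,\qquad w_t=ir_\al,\qquad r_{\al t}=-w_\al,
\]
we get exactly $J'=i\int\bar Rr_\al^2$. The errors in the first two equations are $O(X_2)$ in $W^{5,\infty}$, and so is $g-R$. The errors in the last two are $O(X_1E_0^{1/2}+\|f\|_2)$ in $H^{-2}$. By \eqref{p3},
\[
\Big|\frac d{dt}(E_0+4\Re J)\Big|\ls X_2E_0+\|\delta N\|_2E_0^{1/2}.
\]
Since $E_0(0)\ls\ep^2$, the claim follows from Gronwall's inequality and Proposition \ref{high}.
\end{proof}

\section{Long time behavior: proof of Theorem \ref{T1}}\label{Slong}
\subsection{The normal form}
Let $h=2\Re W$ and
\[
\tilde W=W-P(hW_\al),\qquad\tilde Q=Q-P(hQ_\al),\qquad\tilde u^\pm=\tilde W\pm\Lambda\tilde Q .
\]
Let $\tilde X$ be the norm $X$ of $\tilde u^\pm$.
\begin{lemma}\label{nf}
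Under \eqref{A} we have $\|\tilde u^\pm\|_{H^{s-1}}\ls\cN$ and
\begin{equation}\label{close}
|\tilde X-X|+\|\tilde u^\pm-u^\pm\|_{W^{11,4}}\ls X^{3/2}\cN^{1/2}.
\end{equation}
Moreover $(\partial_t\mp i\Lambda)\tilde u^\pm=G_3\pm\Lambda K_3+\mathcal R^\pm$, where
\begin{align*}
G_3&=-P\big(b_2W_\al+(W_\al^2+|W_\al|^2+\bar W_\al^2)Q_\al+h\,\pa P(Q_\al\bar W_\al-W_\al\bar Q_\al)\big),\\
K_3&=-P\big(b_2Q_\al-h\,\pa(Q_\al^2+P|Q_\al|^2)\big),\qquad b_2=2\Re P(Q_\al\bar W_\al)-2h_\al\Re Q_\al,
\end{align*}
and
\[
\|G_3\|_{H^{12}}+\|K_3\|_{H^{12}}\ls X^2\cN,\qquad\|\mathcal R^\pm\|_{H^{11}}\ls X^3\cN+\nu .
\]
\end{lemma}
\begin{proof}
Direct computation gives
\begin{align*}
\tilde W_t+\tilde Q_\al&=\cT W+P(cQ_\al)-P\big((b+h_t)W_\al+(c-1+h_\al)Q_\al+h\,\pa(W_t+Q_\al)\big),\\
\tilde Q_t-i\tilde W&=\cT Q-iW-P\big((b+h_t)Q_\al+h\,\pa(Q_t-iW)\big).
\end{align*}
Also $b+h_t=2\Re R-b-bh_\al$. Expanding with \eqref{WQ}, we find the cubic terms $G_3$ and $K_3$. Every other term contains $N$, or is built with projections from four factors $f$ with $|f|_7\ls X_1$ and $\|f\|_{H^s}\ls\cN$.

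For $p=4,6,8$ such factors satisfy $\|f\|_{W^{14,p}}\ls X_1^{1-2/p}\cN^{2/p}$, by the Gagliardo--Nirenberg inequality. For $W$, $W_\al$ and $Q_\al$ we can use $X$ in place of $X_1$. Since $P$ is bounded on $L^p$ for $1<p<\infty$, H\"older's inequality gives all the bounds. For $\tilde X-X$ we also use $\|P_\lambda f\|_\infty\ls\lambda^{1/4}\|P_\lambda f\|_4$.
\end{proof}

\subsection{Data that are not localized}
Stationary phase bounds the kernel of $P_\lambda e^{\pm it\Lambda}$ by $C\lambda^{3/4}|t|^{-1/2}$. The $TT^*$ argument then gives $\|P_\lambda e^{\pm it\Lambda}f\|_{L^4_tL^\infty}\ls\lambda^{3/8}\|f\|_2$.

Suppose that $\cN\le\ep^{1/2}$ and $\int_0^TX^2\le1$ on an interval $[0,T]$ with $T\le\delta_0\ep^{-4}$. Then \eqref{A} holds, and Proposition \ref{high} gives $\cN\ls\ep$. By Lemma \ref{nf} and Duhamel's formula,
\[
\|X\|_{L^4(0,T)}\ls\|\tilde X\|_{L^4(0,T)}\ls\ep+\int_0^T(X^2\cN+\nu)\ls\ep .
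\]
Hence $\int_0^TX^2\ls T^{1/2}\ep^2\le\delta_0^{1/2}$. For small $\delta_0$ both assumptions improve, and part (1) follows.

\subsection{The bootstrap assumption for localized data}
Assume \eqref{A} and $X\le C_*\ep\jt^{-1/2}$, where $C_*$ is a large constant and $C_*\ep\ll1$. The implicit constants below do not depend on $C_*$. Put $\delta=CC_*^2\ep^2$, which is as small as we wish. Proposition \ref{high} gives $\cN\ls\ep\jt^\delta$, which improves \eqref{A}. It remains to prove that $X\ls\ep\jt^{-1/2}$. This is clear for $t\le1$, so let $t\ge1$.

Let $f^\pm=e^{\mp it\Lambda}\tilde u^\pm$. Then $2\al\pa f^\pm=e^{\mp it\Lambda}S\tilde u^\pm-tf_t^\pm$. Proposition \ref{scal} and Lemma \ref{nf} give
\begin{equation}\label{prof}
\|f^\pm\|_{H^{s-1}}+\|\al\pa f^\pm\|_{H^{-2}}\ls\ep t^\delta,\qquad\text{hence}\qquad|\hat f^\pm(\xi)|^2\ls\ep^2t^{2\delta}|\xi|^{-1}\langle\xi\rangle^{3-s}.
\end{equation}

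\subsection{The mass in short frequency intervals}
We choose constants $\delta\ll\kappa\ll\theta\ll1$, with $\theta$ absolute. Let $t_0\le t\le2t_0$, $\Xi=t_0^\kappa$ and $\Xi^{-1}\le-\xi_0\le\Xi$. Put $\chi(\xi)=\Xi^{60}\chi_0(\Xi^{60}(\xi-\xi_0))$, where $\chi_0\in C_c^\infty(-\frac12,\frac12)$ is nonnegative with integral one.

\begin{lemma}\label{mass}
We have $\big|\frac d{dt}\int\chi|\hat f^\pm|^2d\xi\big|\ls\ep^2\,\Xi^{61}t^{-1-\theta/40}$.
\end{lemma}
\begin{proof}
Write $D=-i\pa$ and $\psi=\chi(D)\tilde u^\pm$. The contribution of $\mathcal R^\pm$ is $O(\ep^2\Xi^{60}t^{-9/8})$. It remains to bound
\[
I=\Re\int\bar\psi\,G_3\pm\overline{\Lambda\psi}\,K_3 .
\]

\emph{Step 1: truncation.} In $G_3$ and $K_3$, replace $u^\pm$ by the part of $\tilde u^\pm$ with frequencies $t^{-\theta}\ls|\xi|\ls t^\theta$. By the weights in $X$ and by \eqref{close}, the discarded part is $O(t^{-\theta/20}(X\cN)^{1/2})$ in $W^{3,4}$. By H\"older's inequality, $I$ changes by $O(\Xi^{61}t^{-\theta/20}X^2\cN^2)$, which is acceptable.

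Call $p=m_+(D)\tilde u^++m_-(D)\tilde u^-$ a \emph{wave} if $m_\pm$ are real, supported in $t^{-\theta}\ls-\xi\ls t^\theta$, and bounded in $C^{10}$ by $t^{C\theta}$. After the truncation, $\psi$, $\Lambda\psi$, $D^jW$ and $D^jQ$ for $j\le2$ are waves. Any two waves satisfy $\|pp'\|_2\ls\ep t^{-1/2+C\theta}$.

\emph{Step 2: a bilinear gain.} We claim that any two waves satisfy
\begin{equation}\label{null}
\|\Im(p\bar p')\|_2+\|\pa(p\bar p')\|_2\ls\ep t^{-3/2+C\theta}.
\end{equation}
Both functions are sums, over signs $\iota,\iota'$, of integrals
\[
\iint m(\xi,\eta)\,e^{i\al(\xi-\eta)+it\Phi}\,\hat f^\iota(\xi)\overline{\hat f^{\iota'}(\eta)}\,d\xi\,d\eta,\qquad\Phi=\iota|\xi|^{1/2}-\iota'|\eta|^{1/2}.
\]
If $\iota=\iota'$, the symbol $m$ vanishes on $\xi=\eta$; for $\Im(p\bar p')$ this uses that $m_\pm$ are real. On $\xi,\eta<0$ the function $(\partial_\xi+\partial_\eta)\Phi$ has no zero if $\iota\ne\iota'$. If $\iota=\iota'$ it vanishes only on the diagonal, and to first order.

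So the quotient $m/(\partial_\xi+\partial_\eta)\Phi$ is smooth. It and its first derivatives have kernels of $L^1$ norm $O(t^{C\theta})$. We integrate by parts with $\partial_\xi+\partial_\eta$, which annihilates $e^{i\al(\xi-\eta)}$, and gain a factor $t^{-1}$. We estimate the differentiated profile in $L^2$ by \eqref{prof}, and the other factor in $L^\infty$ by $\tilde X$. This proves \eqref{null}.

\emph{Step 3: cancellation.} The outer projections in $G_3,K_3$ can be dropped from $I$, since $\psi$ is holomorphic. By \eqref{null}, the terms containing $\pa P(p\bar p')$ contribute $O(\ep^2t^{-2+C\theta})$. With the same error we can replace $2\Re P(p\bar p')=\Re(p\bar p')+\mathbb H\Im(p\bar p')$ by $\Re(p\bar p')$. No projection is now left.

Each term of $G_3$ and $K_3$ has real coefficients and exactly three derivatives $\pa=iD$. So what remains of $I$ is a real linear combination of imaginary parts of integrals of four waves or conjugate waves. Up to conjugation there are three types.
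\begin{itemize}
\item The integral $\int p_1p_2p_3p_4$ vanishes.
\item We have $\int p_1p_2p_3\bar p_4=-\int\pa^{-1}(p_1p_2)\,\pa(p_3\bar p_4)$, and $p_1p_2$ has frequencies $|\xi|\gtrsim t^{-\theta}$.
\item In $\Im\int(p_1\bar p_2)(p_3\bar p_4)$, each term contains $\Im(p_1\bar p_2)$ or $\Im(p_3\bar p_4)$.
\end{itemize}
By \eqref{null} the last two types are $O(\ep^2t^{-2+C\theta})$. We fix $\theta$ so that $C\theta\le1/2$.
\end{proof}

\subsection{Closing the bootstrap}
Let $\varpi(\xi)=|\xi|^{6/5}\langle\xi\rangle^{22}$ and $t_0\le t\le2t_0$. If $|\xi_0|\notin[\Xi^{-1},\Xi]$, then \eqref{prof} gives $\varpi|\hat f^\pm|^2(\xi_0)\ls\ep^2\Xi^{-1/5}t_0^{2\delta}$. Otherwise $\varpi(\xi_0)\ls\Xi^{24}$, and \eqref{prof} shows that $\int\chi|\hat f^\pm|^2$ differs from $|\hat f^\pm(\xi_0)|^2$ by $O(\ep^2\Xi^{-27}t_0^{2\delta})$. Take $\kappa=\theta/4000$ and $\delta\le\kappa/20$. With Lemma \ref{mass} we obtain, in both cases,
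\[
\varpi(\xi_0)\,\big||\hat f^\pm(\xi_0,t)|^2-|\hat f^\pm(\xi_0,t_0)|^2\big|\ls\ep^2t_0^{-\kappa/10}.
\]
Summing over dyadic $t_0$ gives $\varpi|\hat f^\pm|^2\ls\ep^2$, uniformly in time.

We now use the stationary phase estimate
\[
\|P_\lambda e^{\pm it\Lambda}f\|_\infty\ls t^{-1/2}\lambda^{3/4}\sup_{|\xi|\approx\lambda}|\hat f|+t^{-3/4}\lambda^{1/8}\big\||\hat f|+|\xi\partial_\xi\hat f|\big\|_{L^2(|\xi|\approx\lambda)} .
\]
For $\lambda=1$ it follows by integrating by parts outside a $t^{-1/2}$ neighborhood of the stationary point, and the general case follows by scaling. Together with \eqref{prof} and Bernstein's inequality, it gives
\[
\|P_\lambda\tilde u^\pm\|_\infty\ls\ep t^{-1/2}\lambda^{3/4}\varpi(\lambda)^{-1/2}+\ep t^\delta\min\big(t^{-3/4}\lambda^{1/8}\langle\lambda\rangle^2,\ \lambda^{3/2-s}\big).
\]
The first term is summable against $\lambda^{-1/10}+\lambda^{10}$. In the second we use the first entry for $\lambda\le1$, and the geometric mean with weights $\frac34,\frac14$ for $\lambda\ge1$. Since $s\ge50$, the sum is $O(\ep t^{\delta-9/16})$. Hence $X\ls\tilde X\ls\ep t^{-1/2}$. For $C_*$ large this improves the bootstrap assumption, and Theorem \ref{T1} is proved.\qed

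\section{Coupling the surface with the vorticity}\label{Scoup}
Let $L,d_0\ge1$, $\mathsf K>0$ and $0<\eta\le1$. Put
\[
d=d_0+t,\qquad\cD_t(L)=\{|z|\le Ld,\ \Im z\le-d/L\}.
\]
We consider two cases.
\begin{enumerate}
\item (H1) holds, $\ep_*=\ep+\mathsf Kd_0^{-1/2}$, $\tau=1$ and $T=\delta_1\ep_*^{-4}$.
\item (H1) and (H2) hold, $\ep_*=\ep+\mathsf Kd_0^{-1/4}$, $\tau=11/10$ and $T<\infty$ is arbitrary.
\end{enumerate}
A function $F(z,t)$, $0\le t\le T$, is \emph{admissible} if it is holomorphic in $z$ on $\cD_t(2L)$, with $|F|\le\eta\jt^{-\tau}$ and $|F_t|\le1$. By Cauchy's estimate, $|F_z|\ls\eta\jt^{-\tau-1}$ on $\cD_t(L)$. Let $v_\omega=\frac i{2\pi}\int\frac{d\omega(z')}{\bar z-\bar z'}$. We consider the equation
\begin{equation}\label{ext}
\omega_t+\operatorname{div}\big((v_\omega+\bar F)\,\omega\big)=0,
\end{equation}
where the self-interaction is omitted for point vortices.

\begin{proposition}\label{couple}
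Suppose that to each admissible $F$ there is assigned a solution $\omega_F$ of \eqref{ext} on $[0,T]$, supported in $\cD_t(L)$. Suppose that $\omega_F(t)$ depends weakly continuously on $F$ under uniform convergence. Suppose also that for every $\Phi(z)$ holomorphic on $\cD_t(2L)$, the moment $m=\int\Phi\,d\omega_F$ satisfies, at time $t$,
\begin{equation}\label{V}
|m|+\jt|\dot m|+|\ddot m|\le\mathsf Kd^{-1}\sup|\Phi|.
\end{equation}
If $\delta_1$ and $\ep_*/\eta$ are small, depending only on $L$ and $s$, then \eqref{euler} has a solution on $[0,T]$ with surface data $(W_0,Q_0)$ and vorticity $\omega_F$, for some admissible $F$. It obeys the bounds of Theorem \ref{T1} with $C\ep_*$ in place of $\ep$.
\end{proposition}
\begin{proof}
\emph{Step 1: from the flux to the field.} Let $\mathcal K$ be the set of real $N$ such that, for $l\le s+4$,
\begin{equation}\label{Kset}
|\pa^lN|+\jt|\pa^lN_t|+|\pa^lN_{tt}|+|\al\pa^{l+1}N|+|\al\pa^{l+1}N_t|\le\frac{C_1\mathsf K}{d\,(|\al|+d)} .
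\end{equation}
It is convex and compact in $C^1([0,T];H^{s+3})$. For $N\in\mathcal K$ we can take $\nu+\|SN\|_2\ls C_1\mathsf Kd^{-3/2}$. So Theorem \ref{T1} gives a solution $(W,Q)$ on $[0,T]$, with $C\ep_*$ in place of $\ep$.

Write $\zeta=Z^{-1}(z,t)=z+O(X)$, and let $F$ be the Cauchy integral of $R$:
\[
F(z,t)=\frac1{2\pi i}\int\frac{RZ_\al}{z-Z}\,d\al=\frac{Q'(\zeta)}{Z'(\zeta)}-\frac1{2\pi}\int\frac{N}{z-Z}\,d\al .
\]
On $\cD_t(2L)$ the last integral is $O(\nu d^{-1/2})$. The Cauchy--Schwarz inequality in frequency gives $|Q'(\zeta)|\ls\cN/d$. We also have
\[
|Q'(\zeta)|\ls\sum_\lambda(1+\lambda d)^{-2}\lambda^{1/2}\|P_\lambda\Lambda Q\|_\infty\ls Xd^{-3/5}.
\]
We use the first bound in case (1) and the second in case (2), and get $|F|\ls\ep_*\jt^{-\tau}$. By \eqref{c1} and the maximum principle, $|F_t|\ls X_1\ls\ep_*$. Thus $F$ is admissible.

\emph{Step 2: from the field to the flux.} Define $N'$ by \eqref{flux} with $\omega=\omega_F$. By Lemma \ref{coef}, $\zeta_t$ and $\zeta_{tt}$ are bounded on $\cD_t(2L)$. There $|\al-\zeta|\gtrsim|\al|+d$. So $\Phi=(\al-\zeta)^{-1}$, $\pa^l\Phi$ and $\al\pa^{l+1}\Phi$ are $O((|\al|+d)^{-1})$, and their first two time derivatives are $O((|\al|+d)^{-2})$. By \eqref{V} and the Leibniz rule, $N'\in\mathcal K$ if $C_1=C_1(L,s)$ is large.

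By \S\ref{local}, $W$ and $F$ depend continuously on $N$ in the uniform norm. Hence $N'$ depends continuously on $N$ pointwise, and therefore also in the compact set $\mathcal K$. Schauder's theorem gives a fixed point $N=N'$.

\emph{Step 3: the fixed point solves \eqref{euler}.} The function $\overline{v_\omega}(Z)Z'$ has the same singular part in the lower half plane as $\frac1{2\pi i}\int\frac{d\omega(z')}{\,\cdot\,-Z^{-1}(z')}$. On the real line this gives
\[
\bar P\big(\overline{v_\omega}(Z)Z_\al\big)=-i\bar PN=\bar P(RZ_\al).
\]
So $R-\overline{v_\omega}(Z)$ extends holomorphically to the fluid. The extension is $F$, because the Cauchy integral of $\overline{v_\omega}$ over $\Sigma(t)$ vanishes in $\Omega(t)$.

Thus $v=v_\omega+\bar F$ is divergence free, has curl $\omega$, transports $\omega$, and has boundary value $\bar R$. It follows that $v_t+v\cdot\nabla v+i=-\nabla\Pi$ for some $\Pi$. By \eqref{dt}, $D_t\bar R+i=iAcZ_\al$ is normal to $\Sigma(t)$, so $\Pi$ is constant there. The kinematic condition is $D_tZ=\bar R$.
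\end{proof}

\section{Point vortices: proof of Theorem \ref{T2}}\label{Spv}
Let $F$ be admissible, in either case. Equation \eqref{ext} is the planar point vortex system with $\bar F(z_j,t)$ added to $\dot z_j$. We solve it forward from the given positions. Put $p_l(t)=z_{2l-1}-z_{2l}$, and note that $U_l=-i\lambda_{2l-1}/(2\pi\bar p_l)$.

Let $\vartheta$ be small. Choose $T_0\ge1/\vartheta$ so large that at time $T_0$ the planar motion satisfies
\[
|z^0_{2l-1}-z^0_{2l}-p_l|\le\vartheta,\qquad|z_j^0-U_lT_0|\le\vartheta T_0\quad(j=2l-1,2l).
\]
If $\eta$ and $\ep_0$ are small, then $z_j+id_0$ stays close to $z_j^0$ on $[0,T_0]$, and satisfies the same inequalities with $2\vartheta$. For $t\ge T_0$ make the bootstrap assumption
\[
|p_l(t)-p_l|\le3\vartheta,\qquad|z_j+id_0-U_lt|\le C_2\vartheta t .
\]
Here $C_2$ is large and $C_2\vartheta$ is small, relative to the configuration. Different pairs are then at distance $\gtrsim t$. Each pair is neutral, so it induces on the others a velocity $O(t^{-2})$ with gradient $O(t^{-3})$. Hence
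\[
\dot p_l=O(t^{-3}+\eta t^{-2}),\qquad\dot z_j=U_l+O(\vartheta+t^{-2}+\eta t^{-1}),
\]
and the bootstrap closes. With $F=0$, the same argument shows that $n$ pairs with distinct downward velocities $U_l$, placed at the points $T_0U_l$, form a retreating motion when $T_0$ is large.

For $d_0$ large, the vortices stay in $\cD_t(L)$ for a fixed $L$. Their mutual distances are bounded below, so $|\dot z_j|+|\ddot z_j|\ls1$. Also $|p_l(t)|\ls1$ and $|\dot p_l|\ls\jt^{-2}$. We have
\begin{equation}\label{mom}
\int\Phi\,d\omega=\sum_l\lambda_{2l-1}\,p_l(t)\int_0^1\Phi'\big(z_{2l}+xp_l(t)\big)\,dx .
\end{equation}
Cauchy's estimates give \eqref{V}, with $\mathsf K$ independent of $d_0$. Continuity in $F$ is clear, so Proposition \ref{couple} applies.

Since $A\approx1$ and $Z_\al\approx1$, the strong Taylor sign and chord-arc conditions hold. Under these conditions smooth solutions with point vortices are unique \cite[Theorem 2]{Su}. So the solutions for different $T$ agree, and (1) and (2) follow.

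For the small pair take $d_0=1$, and let $p=z_1-z_2$. Here $\dot p=\overline{F(z_1)-F(z_2)}=O(\eta\jt^{-2}|p|)$. Therefore $p(t)/p(0)=1+O(\eta)$ and $\dot z_j=U_1+O(\eta)$. Moreover $|\ddot z_j|\ls1$ and $|\ddot p|\ls\ell$. Now \eqref{mom} gives \eqref{V} with $\mathsf K\approx\ell^2$, and we conclude as before.\qed

\section{Continuous vorticity: proof of Theorem \ref{T3}}\label{Scont}
\subsection{A coercive dipole}
Let $\cG$ be convolution with $-\frac1{2\pi}\log|z|$, so that $v_\omega=-i\nabla\cG\omega$. Let $B$ be the closed disc of radius $3$ about the origin. The first positive zeros of the Bessel functions $J_0,J_1$ satisfy $j_0<3<j_1$.

\begin{lemma}\label{gap}
If $f\in L^2(B)$ is real and $\int f=\int zf=0$, then $\langle f,\cG f\rangle\le(3/j_1)^2\|f\|_2^2$.
\end{lemma}
\begin{proof}
Separate the angular modes $m$. For $|m|\ge2$, the eigenfunctions of $\cG$ on $B$ are $J_{|m|}(k|z|)e^{im\arg z}$ with $J_{|m|-1}(3k)=0$. The eigenvalue is $k^{-2}\le(3/j_1)^2$.

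For $|m|\le1$ the moment conditions make $\psi=\cG f$ vanish outside $B$, so $\psi\in H^2_0(B)$. The claim becomes $\|\nabla\psi\|_2^2\le(3/j_1)^2\|\Delta\psi\|_2^2$. This is the classical buckling inequality for the disc.
\end{proof}

Let $\mathcal P=\{f\in L^2(B):f\ge0,\ \int f=1,\ \int zf=0\}$. For $\omega_1,\omega_2\in\mathcal P$ and $p=z_1-z_2$ large, put
\begin{equation}\label{split}
\omega=\omega_1(\cdot-z_1)-\omega_2(\cdot-z_2),\qquad\cF(\omega_1,\omega_2,p)=\tfrac12\|\omega\|_2^2-\tfrac12\langle\omega,\cG\omega\rangle .
\end{equation}

\begin{lemma}\label{dip}
Fix $p_*=z_1^*-z_2^*$ with $|p_*|$ large. Then $\cF(\cdot,\cdot,p_*)$ is strongly convex on $\mathcal P^2$. Let $(\omega_1^*,\omega_2^*)$ be its minimizer, $\omega_*$ the corresponding vorticity, and $e=\nabla_p\cF(\omega_1^*,\omega_2^*,p_*)$. There are $\Psi_j\in C^1(B)$, negative on $\partial B$, such that
\begin{equation}\label{EL}
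\omega_j^*=(\Psi_j)_+,\qquad\nabla\Psi_j=(-1)^{j-1}\big(\nabla\cG\omega_*(z_j^*+\cdot)+e\big).
\end{equation}
In particular $\omega_*$ is a Lipschitz travelling wave with velocity $U=ie=-i/(2\pi\bar p_*)+O(|p_*|^{-2})$.
\end{lemma}
\begin{proof}
Let $\cF_0(f)=\frac12\|f\|_2^2-\frac12\langle f,\cG f\rangle$. On $\mathcal P^2$ the linear part of the interaction kernel integrates to zero. So
\[
\cF=\cF_0(\omega_1)+\cF_0(\omega_2)-\tfrac1{2\pi}\log|p|+\iint k_p\,\omega_1\omega_2,\qquad k_p=O(|p|^{-2}).
\]
Lemma \ref{gap} gives strong convexity of $\cF_0$ and of $\cF$.

Let $\omega^0$ be the multiple of $J_0(|z|)\mathbf 1_{|z|\le j_0}$ with mass one. Then $\omega^0=(\Psi^0)_+$, where $\Psi^0=\cG\omega^0+\text{const}$ equals $-\frac1{2\pi}\log(|z|/j_0)$ for $|z|\ge j_0$. Thus $\langle\omega^0-\cG\omega^0,f-\omega^0\rangle\ge0$ for $f\in\mathcal P$, and $\omega^0$ minimizes $\cF_0$. By strong convexity, $\omega_j^*\to\omega^0$ in $L^2$ as $|p_*|\to\infty$.

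The Lagrange multiplier rule gives $\omega_j^*=(\Psi_j)_+$, where $\Psi_j$ is $(-1)^{j-1}\cG\omega_*(z_j^*+\cdot)$ plus an affine function. So $\Psi_j-\Psi^0$ is affine up to a uniformly small error. It tends to zero in measure on $\{|z|\le1\}$, and hence uniformly on $B$. Therefore $\Psi_j<0$ on $\partial B$.

Finally $\int\omega_j^*\nabla\Psi_j=\frac12\int\nabla(\Psi_j)_+^2=0$. So the linear part of the affine function is determined by
\[
-\int\omega_j^*\,\nabla\cG\omega_*(z_j^*+\cdot)=e\qquad(j=1,2),
\]
where we used that $\nabla\log|z|$ is odd. This gives \eqref{EL}.
\end{proof}
We rotate $\omega_*$ so that $U$ has the prescribed downward direction. From now on the constants may depend on $\omega_*$.

\subsection{Solving backward in time}
Let $F$ be admissible in case (2), and let $d_0$ be large. Choose $L$ so that $\cD_t(L)$ contains the disc of radius $2|p_*|$ about $z_1^*-id_0+Ut$. We cut off the stream function of $\bar F$ outside this disc. Let $\omega_F$ be the Yudovich solution of \eqref{ext} with
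\[
\omega_F(T)=\omega_*(\cdot+id_0-UT).
\]
It exists, is unique, and depends continuously on $F$; see \cite[Ch.~8]{MB}. Its positive and negative parts have mass one. Let $z_1(t),z_2(t)$ be their centers of mass, and write $\omega_F$ as in \eqref{split}.

\begin{lemma}\label{back}
For $\eta$ small, the following holds on $[0,T]$, uniformly in $T$. The functions $\omega_j(t)$ are supported in $B$, \eqref{V} holds with a fixed $\mathsf K$, and
\[
|z_j-z_j^*+id_0-Ut|\ls\eta\jt^{-1/10},\qquad\|\omega_j(t)-\omega_j^*\|_\infty\ls\eta^{20/21}\jt^{-1/21}.
\]
\end{lemma}
\begin{proof}
We argue by continuity, backward from $T$. Assume that $\omega_j\in\mathcal P$ and $|z_j-z_j^*+id_0-Ut|\le1$. Put
\[
k(t)=\eta\jt^{-21/10},\qquad\Gamma(t)=\eta\jt^{-11/10},\qquad\Delta=\sum_j\|\omega_j-\omega_j^*\|_2 .
\]
Near the vorticity, $|\nabla F|\ls k$. Since $\int\omega=0$ and $\int\omega v_\omega=0$, we have $\dot p=\int\omega\bar F=O(k)$. Hence $|p-p_*|\ls\Gamma$.

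\emph{Step 1: the $L^2$ error.} Let $\mathcal E=\cF(\omega_1,\omega_2,p)-\cF(\omega_1^*,\omega_2^*,p_*)-e\cdot(p-p_*)$. By strong convexity and the choice of $e$,
\[
\Delta^2\ls\mathcal E+C|p-p_*|^2 .
\]
Since $\|\omega\|_2$ is conserved,
\[
\frac{d\mathcal E}{dt}=-\int\omega\,\big(\bar F-\bar F(z_1)\big)\cdot(\nabla\cG\omega+e);
\]
the constant $\bar F(z_1)$ contributes nothing. As a function of $(\omega_1,\omega_2,p)\in\mathcal P^2\times\mathbb C$, this integral is locally Lipschitz with constant $O(k)$. It vanishes at $(\omega_1^*,\omega_2^*,p_*)$. Indeed, by \eqref{EL}, $\omega(\nabla\cG\omega+e)$ is then the gradient of a compactly supported function, while $\bar F$ is divergence free.

Therefore $|\mathcal E'|\ls k(\Delta+\Gamma)$. Since $\mathcal E(T)=0$, we get
\[
\Delta(t)^2\ls\Gamma(t)^2+\Gamma(t)\sup_{[t,T]}\Delta .
\]
As $\Gamma$ decreases, this gives $\Delta\ls\Gamma$.

\emph{Step 2: confinement.} It follows that $\dot z_j=U+\bar F(z_j)+O(\Gamma)=U+O(\Gamma)$, which gives the bound for $z_j$. For $f$ supported in $B$,
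\[
\|v_f\|_\infty\ls\|f\|_{21/10}\le\|f\|_2^{20/21}\|f\|_\infty^{1/21}.
\]
The norm $\|\omega\|_\infty$ is conserved. By \eqref{EL}, for $z\in B$,
\[
(v_\omega+\bar F)(z_j+z)-\dot z_j=(-1)^ji\nabla\Psi_j(z)+O(\Gamma^{20/21}).
\]
The main term is orthogonal to $\nabla\Psi_j$. So along a particle path $x(t)$ in $z_j+B$,
\[
\Big|\frac d{dt}\Psi_j\big(x(t)-z_j(t)\big)\Big|\ls\eta^{20/21}\jt^{-22/21},
\]
which is integrable. A particle that carries vorticity has $\Psi_j\ge0$ at time $T$, so it keeps $\Psi_j\ge-C\eta^{20/21}$. Since $\Psi_j<0$ on $\partial B$, it stays away from $\partial B$. This closes the continuity argument.

Next follow any particle of $z_j+B$ forward, until it leaves this disc or until time $T$. At that moment $\omega_j=\omega_j^*$ at the particle. Along the path $\omega_j$ is constant and $\omega_j^*=(\Psi_j)_+$ varies as above. This gives the $L^\infty$ bound.

\emph{Step 3: the moments.} Normalize $\sup|\Phi|=1$. Then $|m|\ls d^{-1}$, because $\int\omega=0$. Also
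\[
\dot m=\int\Phi'\,(v_\omega+\bar F)\,\omega=\Phi'(z_1)\dot p+O(d^{-2})=O(\jt^{-1}d^{-1}).
\]
For $\ddot m$ we symmetrize:
\[
\dot m=\int\Phi'\bar F\omega+\frac i{4\pi}\iint\frac{\Phi'(z)-\Phi'(z')}{\bar z-\bar z'}\,\omega(z)\omega(z') .
\]
Differentiate along the flow, whose velocity is bounded. The first term gives $O(d^{-1})$, since $F_t$ and $F_z$ are bounded. The kernel of the second has gradient $O(d^{-2}|z-z'|^{-1})$, which is integrable. Hence $|\ddot m|\ls d^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
Apply Proposition \ref{couple} with $\eta$ a large fixed multiple of $\ep_*$. For each $T$ we get a solution on $[0,T]$ with the given surface data. It satisfies \eqref{decay}, \eqref{Kset} and Lemma \ref{back}, with constants independent of $T$.

Let $T\to\infty$ along a subsequence. On compact time intervals $N$ converges in $C^1_tH^{s+3}$, so $W$, $Q$ and $F$ converge by \S\ref{local}. The vorticities converge weakly-$*$, and their velocities, which are uniformly log-Lipschitz, converge uniformly. The limit satisfies \eqref{flux}, \eqref{ww} and \eqref{ext} for all $t\ge0$. By Step 3 of Proposition \ref{couple}, it is a global solution of \eqref{euler}.

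The bounds pass to the limit. Since $\omega_*$ is Lipschitz, Lemma \ref{back} gives \eqref{conv}. Finally, let $\varphi_{t,t'}$ be the flow from time $t$ to time $t'$ of $v_\omega+\bar F$, with $\bar F$ cut off as above. It is a homeomorphism, and $\omega(t)=\omega(t')\circ\varphi_{t,t'}$. By \eqref{conv}, $\omega(t)$ is the uniform limit, as $t'\to\infty$, of the continuous functions $\omega_*(\varphi_{t,t'}+id_0-Ut')$. Hence $\omega(t)$ is continuous for every $t\ge0$.\qed

\end{document}
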